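# The geometric cobordism hypothesis by adjoining adjoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the geometric cobordism hypothesis of Grady–Pavlov, in all dimensions and for arbitrary geometric structures. We read a bordism as a path of bordisms of one dimension less and approximate it from the inside by zigzags. This shows that raising the dimension by one amounts to freely adjoining right adjoints. The proof uses no Morse theory.

## 1 Introduction

The cobordism hypothesis of Baez–Dolan [BD] and Hopkins–Lurie [Lu] asserts that a framed, fully extended topological field theory is the same thing as its value on a point. Grady–Pavlov [GP1] extend it to bordisms with geometric structures. Their proof, like Lurie's outline, filters the bordism category by the index of handles and matches handle cancellations with triangle identities. We give a proof in which critical points are never classified.

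A *geometric structure* is a simplicial presheaf $\mathcal S$ on the site $\mathsf{FEmb}_d$. Objects of this site are submersions $T\to U$ with $d$-dimensional fibers and cartesian base. Morphisms are fiberwise open embeddings, and covers are open covers of total spaces. We write $\mathfrak{Bord}_d^{\mathcal S}$ for the smooth bordism category with isotopies. Like [GP1], we take as given the following theorem from a separate paper. It makes no assumption about duals.

**Theorem 1.0.1** (Locality [GP2]). Let $\mathcal C$ be a smooth symmetric monoidal $(\infty,d)$-category. The functor $\mathcal S\mapsto\mathrm{Fun}^\otimes(\mathfrak{Bord}_d^{\mathcal S},\mathcal C)$ inverts Čech-local equivalences and sends homotopy colimits to homotopy limits.

We prove both main theorems of [GP1]. In each, $d\ge0$ and $\mathcal C$ is a smooth symmetric monoidal $(\infty,d)$-category with duals.

**Theorem 1.0.2** (Geometric framed cobordism hypothesis). For every cartesian space $U$, the object $\mathrm{Fun}^\otimes(\mathfrak{Bord}_d^{\mathbf R^d\times U\to U},\mathcal C)$ is a smooth symmetric monoidal ∞-groupoid. Evaluation at the point is an equivalence
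$$\mathrm{Fun}^\otimes(\mathfrak{Bord}_d^{\mathbf R^d\times U\to U},\mathcal C)\simeq\mathcal{M}\mathrm{ap}(U,\mathcal C^\times).$$

**Theorem 1.0.3** (Geometric cobordism hypothesis). Set $\mathcal C_d^\times(T\to U)=\mathrm{Fun}^\otimes(\mathfrak{Bord}_d^{T\to U},\mathcal C)^\times$. For every $\mathcal S$, the object $\mathrm{Fun}^\otimes(\mathfrak{Bord}_d^{\mathcal S},\mathcal C)$ is a smooth symmetric monoidal ∞-groupoid, naturally equivalent to $\mathcal{M}\mathrm{ap}_{\mathsf{FEmb}_d}(\mathcal S,\mathcal C_d^\times)$.

No result proved in [GP1] is used. Locality is not reproved here. It enters only in §4.1, to pass from manifolds immersed in $\mathbf R^d$ to other structures. The remaining inputs are the Smale–Hirsch theorem and general facts about categories and sheaves, stated in §§2–3. The comparison of $\mathfrak{Bord}_d$ with the bordism categories of [Lu, CS] is a separate question (see [GP3]), which we do not address.

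Three ideas replace the index filtration, handle cancellation, the exchange principle, and the decomposition of $\mathrm O(d)$ used in [GP1].

- A domain in $\mathbf R^{n+1}$ is a path of domains in $\mathbf R^n$. It is an increasing union of *step paths*, which jump up and down finitely often. A step path can be evaluated by using right adjoints for the downward jumps.
- The value on a smooth path is therefore forced to be a colimit. A colimit is functorial, so there are no higher coherences to construct. One only has to check that certain maps are invertible.
- The one relation needed for these checks is that changes with disjoint supports commute with adjoints. It follows from the interchange law.

### 1.1 Previous work on the cobordism hypothesis

Lurie's outline [Lu] depends on framed generalized Morse functions, whose contractibility is proved in [EM]. Haugseng–Nikolaus [HN] prove its unfolding step. Dimension one is treated by Harpaz [Ha] and Ayala–Francis [AF2]. In [AF1] the general case is deduced from a conjecture on factorization homology. Schommer-Pries has announced a relative tangle hypothesis [SP]. To our recollection it also relies on h-principles, but we have no text to compare with.

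Our grids with height functions follow [Lu, CS], and our use of stalks follows [GP2, GP3].

### 1.2 Previous work on adjoining adjoints

Zigzag descriptions of free adjoints go back to Dawson–Paré–Pronk [DPP]. The closest work to ours is Riva–Rovelli [RR], who treat ∞-categories and propose iterating the construction as an approach to the cobordism hypothesis. Clarke–Scherer–Zeilberger [CSZ] and Abellán [Ab] describe free bifibrations by zigzags, and Lemma 4.4.2 is an elementary version of their results. Our contribution is the passage from zigzags to smooth bordisms.

Inverting the mate of a crossing is familiar from presentations of the oriented Brauer category [Br]. Lemma 4.2.1 uses fragmentation as in [Th]. The treatment of collars in §4.4 is analogous to the noncharacteristic deformation lemma [KS].

## 2 Smooth $(\infty,d)$-categories with duals

### 2.1 Conventions

"Category" means ∞-category and "2-category" means $(\infty,2)$-category. An $(\infty,N)$-category is a complete $N$-fold Segal space. It is a complete Segal space in each direction when the other indices are fixed [JFS, Lemma 2.8]. It is also *globular*: once one index is $0$, it is constant in the later ones. Symmetric monoidal ones are special $\Gamma$-objects, and smooth ones are sheaves of these on the site $\mathsf{Cart}$ of cartesian spaces.

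We say that $\mathcal C$ *has duals* if its objects are dualizable and its $k$-morphisms have right adjoints for $1\le k<d$. This is all we use about the fibrant objects of [GP1, §2.3]. As there, $\mathrm{Fun}^\otimes$ is the internal hom for Day convolution on $\mathsf{Cart}\times\Gamma\times\Delta^{d}$, and $\mathcal C^\times$ is the value at $0\in\Delta^d$. We have $\mathcal M\mathrm{ap}(U,\mathcal C^\times)(V)=\mathcal C^\times(U\times V)$.

A presheaf of categories is regarded as a presheaf of spaces with one more simplicial direction, given by chains of morphisms.

The space of maps between presheaves $X$ and $D$ is a limit of the spaces $\mathrm{Map}(X(a),D(b))$, indexed by the arrows of the indexing category. Suppose we compare spaces of maps subject to conditions that are stable under the structure maps. It then suffices to fix $a$ and allow an arbitrary target. We call this arguing *levelwise*.

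### 2.2 Adjoints

A commutative square $vf=f'u$ in a 2-category is *adjointable* if $f,f'$ have right adjoints $f^*,f'^*$ and the mate $uf^*\to f'^*v$ is invertible. Adjointable squares can be pasted. A square of left adjoints with two opposite sides invertible is adjointable. In a limit of 2-categories, adjoints and adjointability are detected factorwise.

Let $P$ be a category with a class of arrows, called *collars*, and a class of *disjoint squares* closed under transposition. A functor from $P$ to a 2-category is *admissible* if it inverts collars, sends every arrow to a left adjoint, and sends disjoint squares to adjointable squares.

**Lemma 2.2.1.** There is an essentially surjective functor $P\to P^{\rm adj}$ such that, for every 2-category $\mathcal E$, the map $\mathrm{Map}(P^{\rm adj},\mathcal E)\to\mathrm{Map}(P,\mathcal E)$ is a monomorphism onto the admissible functors. The 2-category $\mathrm{Adm}=\mathrm{Fun}(P^{\rm adj},\mathrm{Cat})$ consists of admissible functors $P\to\mathrm{Cat}$, transformations with adjointable naturality squares, and all modifications.

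*Proof.* For the walking adjunction $\mathrm{Adj}$, the map $\mathrm{Map}(\mathrm{Adj},\mathcal E)\to\mathrm{Map}([1],\mathcal E)$ is a monomorphism onto the left adjoints [RV, §4]. Attach $\mathrm{Adj}$ along each arrow of $P$, then invert the collars and the specified mates.

For the second claim, take $\mathcal E=\mathrm{Cat}$ and $\mathcal E=\mathrm{Fun}([1],\mathrm{Cat})$. An arrow of the latter has a right adjoint exactly when the corresponding square is adjointable. Modifications are transformations into $\mathrm{Fun}([1],F(-))$. ∎

For admissible $F:P\to\mathrm{Cat}$, write $f_!\dashv f^*$ for the functors induced by $f$. The associated cocartesian fibration $E\to P$ is also cartesian.

For a category $Y$ over $P$, the free cocartesian fibration on $Y$ is $Y\times_P\mathrm{Fun}([1],P)$ [GHN, Theorem 4.5]. Thus a functor $Y\to E$ over $P$ extends uniquely to it so that the canonical arrows become cocartesian. Equivalently, such functors are natural transformations $Y_{/B}\to F(B)$. The dual statement holds for cartesian arrows.

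### 2.3 Removing times

Our objects will carry auxiliary real numbers, called times. The following results remove them.

**Lemma 2.3.1.** Let $p:\mathcal X'\to\mathcal X$ and $\tau:\mathcal X'\to\mathbf R\cup\{\infty\}$ be functors. Assume:

1. $\mathrm{Map}(x,y)\to\mathrm{Map}(px,py)$ is an equivalence whenever $\tau x<\tau y$;
2. every object of $\mathcal X$ has a lift at every real time.

Let $W$ be a class of arrows inverted by $p$, such that every object receives arrows of $W$ from arbitrarily early times. Then $p$ is the localization at $W$.

*Proof.* Let $W'$ consist of all arrows inverted by $p$, and let $e:x\to y$ be in $W'$. By (1), an arrow of $W$ into $y$ from a time before $\tau x$ factors as $ee'$ with $e'\in W'$. Likewise some $e'e''$ lies in $W$. So inverting $W$ inverts $e'$, and hence $e$.

The localization at $W'$ is presented by the simplicial space $[k]\mapsto|\mathrm{Fun}([k],\mathcal X')^{W'}|$, where the superscript retains only transformations with components in $W'$ [MG, Theorem 3.8]. It therefore suffices to show that the category of lifts of a chain $[k]\to\mathcal X$ is weakly contractible.

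There are lifts at strictly increasing, arbitrarily early times. By (1), such a lift has a contractible space of maps to any lift whose times are all later. So the category of lifts is cofiltered. ∎

**Corollary 2.3.2.** Let $X'\to X\times N\mathbf R$ be a map of simplicial spaces, and write $X'(t_0,\dots,t_p)$ for the fibers over $N\mathbf R$. Assume:

1. degeneracies identify $X'(t_0,\dots,t_p)$ with the fiber obtained by deleting repeated times;
2. $X'(t_0,\dots,t_p)\simeq X_p\times_{X_0^{p+1}}\prod_jX'(t_j)$ whenever $t_0<\dots<t_p$;
3. each $X'(t)\to X_0$ is surjective on $\pi_0$.

Let $W$ be a set of edges of $X'$ whose images in $X$ are homotopic to degenerate edges. Assume every vertex receives edges of $W$ from arbitrarily early times. Then, for a complete Segal space $D$, the map $\mathrm{Map}(X,D)\to\mathrm{Map}(X',D)$ is a monomorphism onto the maps inverting $W$.

*Proof.* For a simplicial space $Y$ over $X$, define $Y'$ by the formula in (2), with degeneracies added freely. This construction preserves colimits. If $Y$ is a simplex, Lemma 2.3.1 applies to $Y'\to Y$. Writing $X$ as a colimit of simplices proves the claim when $W$ consists of all edges over degenerate edges.

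Those edges, and $W$, lie in the Segal space $Y'$ for $Y=X_0$. The first paragraph of the proof of Lemma 2.3.1 shows that they are inverted once $W$ is. ∎

## 3 Categories of bordisms

### 3.1 Smooth families

For a presheaf $G$ on $\mathsf{Cart}$, put $|G|=\operatorname{colim}_qG(\Delta^q)$, using extended smooth simplices. We use the following standard facts; see [MW, §2.4 and Appendix A] and [BBP].

**(S1)** A stalkwise equivalence induces an equivalence on $|{-}|$. This also holds for presheaves of categories, by passing to chains. The presheaf $V\mapsto|G(V\times-)|$ is homotopy constant.

**(S2)** For a sheaf $G$, the homotopy groups of $|G|$ are computed by smooth families over compact manifolds. This gives three criteria.

- A subsheaf is equivalent to $G$ if every compact family deforms into it, with members already in it staying in it.
- A map with convex, locally nonempty fibers is an equivalence.
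- If smooth homotopies of families over disks lift along a map, its fibers are homotopy fibers.

These apply to our stacks of manifolds, since automorphisms can be removed by adding a contractible choice of embedding into $\mathbf R^\infty$. When deforming a compact family of germs, we first choose a representative.

**Theorem 3.1.1** (Smale–Hirsch; see [Hi], [Gr, §2.2]). Let $W$ be a compact $n$-manifold obtained from a codimension-zero submanifold $W_0$ by attaching handles of index less than $n$. Let $O\subset\mathbf R^n$ be open. Then $\mathrm{Imm}(W,O)\to\mathrm{Imm}(W_0,O)$ is a Serre fibration. The derivative identifies its fibers, up to weak equivalence, with the corresponding spaces of formal immersions.

### 3.2 Grids

A *cut* is an open set $\{g<0\}$, where $0$ is a regular value of $g$. Suppose $A\subset B$ are cuts that agree outside a compact set, and $g$ defines $A$. Then $B$ is defined by $g-p$ for some $p\ge0$ supported near that set. This is clear locally, since both cuts are subgraphs near a common boundary point. A partition of unity gives the global statement.

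**Definition 3.2.1.** Fix $0\le k\le n$, $\ell\in\Gamma$ and $m\in\Delta^{n+1}$. A *$k$-grid* consists of an $n$-manifold $M$, a local diffeomorphism $\iota:M\to\mathbf R^n$, and the following data.

- For $i\le k$, a function $h_i$ and times $t^i_0\le\dots\le t^i_{m_i}$. These give a chain of open sets $\{h_i<t^i_j\}$.
- For $k<i\le n+1$, an increasing chain of $m_i+1$ cuts.

The *core* is the set of points lying between the first and last member of every chain, boundaries included. It must be compact, and it carries a locally constant labeling by $\{1,\dots,\ell\}$. Only the germ along the core is retained.

An *$i$-face* is the intersection of the core with a level set $h_i=t^i_j$, or with the boundary of a cut, in direction $i$. For $i\le n$, we require at each point of an $i$-face:

- **(G1)** in every direction $j>\max(i,k)$, the cuts coincide near the point;
- **(G2)** the conormals in directions $i,\dots,n+1$ are independent, where the conormal in direction $j\le k$ is $dh_j$.

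Maps in $\Delta$ delete or repeat members of a chain. Maps in $\Gamma$ relabel, and discard components sent to the basepoint. Smooth families, with core proper over the parameter space, form a stack $\mathfrak G^k(\ell,m)$.

By (G2) there are no 1-faces. So direction 1 of a 0-grid just assigns components of the core to $m_1$ slabs. For $n=d$, the other directions form a globular bordism in the sense of [GP2], with the structure "ét" of fiberwise local diffeomorphisms to $\mathbf R^d$. Throughout, we read compactness of cores in [GP1] as properness in families.

**Lemma 3.2.2.** Let $n=d$ and $\mathfrak B(\ell,m)=|\mathfrak G^0(\ell,1,m)|$. Then $|\mathfrak G^0|$ is the delooping $(\ell,p,m)\mapsto\mathfrak B(\ell\wedge p,m)$. The object $\mathfrak{Bord}_d^{\text{ét}}$ is stalkwise equivalent to the constant presheaf with value $\mathfrak B$.

*Proof.* The first claim is the preceding remark. By definition, $q$-simplices of $\mathfrak{Bord}_d^{\text{ét}}(V)$ are $V\times\Delta^q$-families of bordisms in which $M$ is constant and $\iota$ is independent of $\Delta^q$. Near a compact fiber of the core, any family of local diffeomorphisms $M\to\mathbf R^d$ is uniquely isomorphic to a constant family. So these restrictions disappear on stalks, and (S1) applies. ∎

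### 3.3 Linear bordisms

The induction will use a discrete model in which all cuts but the last are coordinate hyperplanes.

**Definition 3.3.1.** Fix $\ell\in\Gamma$ and $m\in\Delta^n$. Times $t^i_j$ determine a box $Q=\prod_i[t^i_0,t^i_{m_i}]$ and *$i$-walls* $\{x_i=t^i_j\}$. The category $T_n(\ell,m)$ is defined as follows.

- An object consists of times and a labeled germ of $(M,\iota,A)$ along the compact set $\partial A\cap\iota^{-1}Q$. Here $A$ is a cut, invariant under $\partial_i,\dots,\partial_n$ near the $i$-walls.
- A morphism preserves times. It is a labeled germ of $(M,\iota,A\subset B)$ along the compact set $(\bar B\setminus A)\cap\iota^{-1}Q$, with $A=B$ near the walls.

Composition glues two germs along a neighborhood of the middle boundary. Away from that neighborhood they lie on opposite sides of it, so the result is Hausdorff.

Chains of morphisms are thus $n$-grids with $h=\iota$. Gluing along walls makes $T_n$ a Segal object in every direction. We distinguish three kinds of cells.

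- A *collar* is a morphism $A\subset B$ that can be interpolated by a smooth increasing family of cuts.
- A *disjoint square* is a square defined by functions $g,\ g-p,\ g-q,\ g-p-q$, where $p,q\ge0$ have disjoint supports missing the walls.
- A *constant cell in direction $i$* is an object of degree $(m_1,\dots,m_{i-1},1,0,\dots,0)$ of the form $A\times\mathbf R^{n-i+1}$, where $A$ is an object of $T_{i-1}$.

For a symmetric monoidal $(\infty,N)$-category $D$ with $N>n$, let $\mathrm{Th}_n(D)$ be the space of maps $T_n\to D$ that send collars and constant cells to equivalences. The unused indices of $D$ are set to $0$.

The category $T_0(1)$ has one object, and its morphisms are finite sets. The *point* of $T_0$ is the one-element set. For $n\ge1$, the *point* is the cut $\{x_1>0\}\subset\mathbf R^n$, in degree $(1,0,\dots,0)$.

**Construction 3.3.2.** Let $K\subset Q$ be a finite union of closed boxes missing the walls. A morphism $Z\subset A$ is *$K$-strict* if $\bar Z\cap\iota^{-1}K\subset A$. Composing a $K$-strict morphism with any morphism, on either side, preserves strictness. Write $j_KA$ for the presheaf of $K$-strict morphisms into $A$.

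Let $g$ define $A$. Choose decreasing cutoff functions $\beta_\nu$ on $Q$, equal to $1$ near $K$, with supports shrinking to $K$. For small $\varepsilon_\nu\downarrow0$, put
$$A_\nu=\{g+\varepsilon_\nu\beta_\nu<0\}.$$
We call this a *tight approximation*. All of its maps, and the maps $A_\nu\to A$, are collars.

A $K$-strict morphism is strict over a neighborhood of $K$. It therefore factors through $A_\nu$ for large $\nu$, uniquely once $\nu$ is large enough. Hence $j_KA$ is the ind-object $(A_\nu)$.

**Lemma 3.3.3.** Let $P=T_n(\ell,m)$. Let $P(V)$ be the category of $V$-families whose times and germs along the walls are locally constant. Then
$$P[\text{collars}^{-1}]\simeq\operatorname{colim}_qP(\Delta^q).$$
In particular, a functor that inverts collars sends isotopic diagrams to equivalent diagrams.

*Proof.* A family of collars is homotopic to an identity, so it is invertible in the colimit. Let $P_0$ be the stalk at the origin of some $\mathbf R^q$. By (S1), it suffices to show that the inclusion of constant families $P\to P_0$ becomes an equivalence after inverting collars. Evaluation at the origin is a retraction.

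Let $A\in P_0$ be constant outside $K$, with central fiber $A_0$. Strictness is an open condition. So each $K$-strict morphism $Z\to A_0$ extends uniquely to a morphism from the constant family $Z$ to $A$. The ind-object $j_KA_0$ therefore maps naturally to both $A$ and $A_0$, and both maps consist of collars.

After localization, $A\mapsto A_0$ is thus naturally equivalent to the identity on families constant outside $K$. These equivalences are compatible with the maps $j_{K'}\to j_K$ for $K\subset K'$. Every germ of a family is constant outside some $K$. ∎

## 4 The geometric cobordism hypothesis

The proof has the following steps.

- In §4.2 we show that disjoint squares are automatically adjointable.
- In §§4.3–4.4 we show that paths starting at an object form the free admissible functor on that object.
- In §4.5 we deduce that $T_{n+1}$ is obtained from $T_n$ by adjoining right adjoints.
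- In §4.6 we compare $T_n$ with the bordism category.

### 4.1 Proof of the geometric cobordism hypothesis

We state the two supporting propositions here and prove them afterwards. In both, $D$ is symmetric monoidal, and the maps are compatible with evaluation at the point.

**Proposition 4.1.1.** Let $D$ be an $(\infty,N)$-category with $N\ge n+2$. There is a monomorphism $\mathrm{Th}_{n+1}(D)\to\mathrm{Th}_n(D)$. Its image consists of the theories that send every morphism of every $T_n(\ell,m)$ to a left adjoint in the 2-category $D(\ell,m)$.

**Proposition 4.1.2.** For an $(\infty,n+1)$-category $D$, there is an equivalence $\mathrm{Map}(|\mathfrak G^0|,D)\simeq\mathrm{Th}_n(D)$.

**Corollary 4.1.3.** Let $C$ be a symmetric monoidal $(\infty,d)$-category. Evaluation at the point, $\mathrm{Map}(\mathfrak B,C)\to C^\times$, is a monomorphism. If $d\ge1$, its image consists of dualizable objects. If $C$ has duals, it is an equivalence.

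*Proof.* Let $D$ be the delooping of $C$, so that $\mathrm{End}_D(1)=C$. Apply the adjunction between delooping and endomorphisms of the unit, levelwise in $\Delta^d$. With Lemma 3.2.2 and the propositions, this gives
$$\mathrm{Map}(\mathfrak B,C)\simeq\mathrm{Map}(|\mathfrak G^0|,D)\simeq\mathrm{Th}_d(D)\hookrightarrow\cdots\hookrightarrow\mathrm{Th}_0(D)\simeq C^\times.$$
The last equivalence holds because finite sets and bijections form the free commutative monoid on one generator. The composite is evaluation at the point. This is the point of [GP1] if we use the coordinates $(x_2,\dots,x_d,-x_1)$ on $\mathbf R^d$.

Left adjoint 1-morphisms of $D$ are dualizable objects of $C$, which gives the second claim. If $C$ has duals, the $k$-morphisms of $D$ have right adjoints for $1\le k\le d$. By the Segal conditions, so do all 1-morphisms of each 2-category $D(\ell,m)$ in Proposition 4.1.1. Every displayed monomorphism is then an equivalence. ∎

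**Proof of Theorem 1.0.2.** By definition, $\mathfrak{Bord}_d^{\mathbf R^d\times U\to U}$ is the product of the representable presheaf $U$ with $\mathfrak{Bord}_d^{\mathbf R^d}$. Replacing $\mathcal C$ by $\mathcal C(U\times-)$, we may assume $U$ is a point.

The structure "ét" is the sheafification of the representable $\mathbf R^d$. By Theorem 1.0.1 and Lemma 3.2.2, we may replace the bordism category by the constant presheaf $\mathfrak B$. The value of $\mathrm{Fun}^\otimes$ at $(V,\ell,m)$ is then
$$Y_m=\mathrm{Map}(\mathfrak B,C^{\Delta^m}),\qquad C=\mathcal C(V,\ell\wedge-).$$
Corollary 4.1.3 gives $Y_0\simeq C(0)$, which is the required equivalence on cores. It remains to show that $Y_0\to Y_m$ is an equivalence.

Globular objects form a coreflective subcategory of multisimplicial spaces (compare [Hg, Proposition 4.12]). The coreflection $R$ is given recursively by
$$R(X)_{p,\bullet}=R(X_{p,\bullet})\times_{R(X_{0,\bullet})^{p+1}}X_{0,0}^{p+1}.$$
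This formula preserves Segal conditions and completeness, and it leaves $X_{\bullet,0}$ unchanged. Since $\mathfrak B$ is globular, we may apply Corollary 4.1.3 to $R(C^{\Delta^m})$.

It follows that $Y_m$ is a union of components of $C(m)$, consisting of dualizable objects of
$$\mathrm{Fun}\big([m_1],C(\bullet,m_2,\dots,m_d)\big).$$
Such an object is a chain of equivalences, because a monoidal transformation is invertible on dualizable objects. By completeness and globularity, these chains form the subspace $C(0,m_2,\dots,m_d)\simeq C(0)$. That subspace is the image of $Y_0$, so $Y_m\simeq Y_0$. ∎

**Proof of Theorem 1.0.3.** Consider the structures $\mathcal S$ for which $\mathrm{Fun}^\otimes(\mathfrak{Bord}_d^{\mathcal S},\mathcal C)$ is an ∞-groupoid. By locality, this class is closed under local equivalences and homotopy colimits. It contains every $\mathbf R^d\times U\to U$ by Theorem 1.0.2.

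An open subset of $\mathbf R^d\times U$ is covered by open boxes, whose intersections are boxes or have empty total space. So the class contains these open subsets. Every submersion is covered by charts whose intersections are such open subsets. The class therefore contains all representables, and hence every $\mathcal S$.

By locality, $\mathcal C_d^\times$ is a sheaf. Both sides of the asserted equivalence send colimits in $\mathcal S$ to limits, and they agree on representables by the Yoneda lemma. ∎

### 4.2 Disjoint squares

**Lemma 4.2.1.** Let $F\in\mathrm{Th}_n(D)$ send all morphisms to left adjoints. Then each functor $T_n(\ell,m)\to D(\ell,m)$ is admissible.

*Proof.* Take a disjoint square given by $g,p,q$. We express it through a product in which each factor sees only one of $p$ and $q$.

If $n=0$, label the two supports separately. The square is then the image, under the fold map, of a square in $T_0(2\ell)$. In each factor of $D(2\ell)=D(\ell)^2$, two opposite sides are invertible. So the square is adjointable.

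Let $n\ge1$. Choose a partition of unity $\rho_1,\dots,\rho_r$ on the support of $p$, subordinate to small balls. For $c>0$, put
$$\sigma_j=\rho_1+\dots+\rho_j,\qquad\tau_j=\frac{\sigma_j}{\sigma_j+c(1-\sigma_j)}.$$
For generic $c$, zero is a regular value of each $g-\tau_jp$. Where $0<\sigma_j<1$ and $p>0$, this follows from Sard's theorem, after solving the equation for $c$. At any other zero, the differential is that of $g$ or of $g-p$.

Do the same for $q$. By pasting, we may assume that $p$ and $q$ are supported in disjoint balls in $M$.

By Lemma 3.3.3, we may change the square by an isotopy of $M$. Shrink the two balls toward points with different $x_n$-coordinates. Choose a value $c'$ between their $x_n$-ranges that is not a wall and is regular for $x_n$ on $\{g=0\}$.

Next, make the square invariant under $\partial_n$ near $x_n=c'$. To do this, pull it back along a monotone map of the last coordinate that is constant near $c'$ and is the identity outside a small neighborhood. This is again an isotopy.

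We can now add the wall $x_n=c'$. The square becomes the composite, in direction $n$, of two squares, each having two opposite sides invertible. Its image in the Segal fiber product is adjointable. Hence so is its image under the composition 2-functor. ∎

### 4.3 Paths

Fix $P=T_n(\ell,m)$, an object $A\in P$ and a number $t\in\mathbf R$. Write $s=x_{n+1}$ and call it time. Write $d_x$ for the differential in the other coordinates.

**Definition 4.3.1.** The category $\mathrm{Path}$ is defined like $T_{n+1}$, but over $Q\times[t,\infty)$, with properness in place of compactness. A path equals $A\times\mathbf R$ near $s=t$ and is invariant in time for large $s$. Morphisms are trivial near the walls and near $s=t$. They need not be trivial at infinity.

The value at infinity is a functor $\mathrm{Path}\to P$. Its fiber $\mathrm{Path}_B$ is the union of the full subcategories $\mathrm{Path}_B^{t'}$ of paths that are constant from just before $t'$ on. These are the hom categories from $(t,A)$ to $(t',B)$ in the 2-category $T_{n+1}(\ell,m,\bullet)$. By *collars* in $\mathrm{Path}$ we mean their collars.

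We always choose defining functions that are independent of time near the walls, near $s=t$, and for large $s$. All computations take place near the core. There, functions can be transported for a short time along $\partial_s$.

Let $f:B\to B'$ be represented by cuts in $M$. A *ramp* for $f$ is a cut $\Theta\subset M\times\mathbf R$ that increases with time, starting as $B$ and ending as $B'$. For example, suppose $g$ and $g-p$ define $B$ and $B'$. Then
$$\{g-\chi(s)p<0\}$$
is a ramp, where $\chi$ rises from $0$ to $1$ on $[0,1]$ with positive derivative inside. Write $\bar\Theta$ for the time reverse of $\Theta$, and $\Theta[r]$ for its delay by $r$.

If a path $\Omega$ has become constant at $B$, appending a ramp gives an *up-step* $\Omega\to\Omega*\Theta$. If it has become constant at $B'$, we obtain a *down-step* $\Omega*\bar\Theta\to\Omega$. Both lie over $f$.

The inclusion $\Theta[r]\subset\Theta$ is a collar. If $\Theta\subset\Theta'$ are ramps for the same $f$, then for large $r$,
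$$\Theta[r]\subset\Theta'[r]\subset\Theta\subset\Theta'.$$
By two-out-of-six, *inverting collars inverts every inclusion of ramps*.

Let $H(B)$ be the comma category $\mathrm{Path}_{/B}$, localized at collars and up-steps. This defines a functor $H:P\to\mathrm{Cat}$.

**Lemma 4.3.2.** For $t'>t$, the functor $\mathrm{Path}_B^{t'}[\text{collars}^{-1}]\to H(B)$ is an equivalence.

*Proof.* Compressing time linearly and applying Lemma 3.3.3 shows that the left side is independent of $t'$. So we may replace $\mathrm{Path}_B^{t'}$ by $\mathrm{Path}_B$.

Let $(\Omega,f)\in\mathrm{Path}_{/B}$, and let $\Theta$ be a ramp for $f$. For $\Omega'\in\mathrm{Path}_B$,
$$\mathrm{Hom}((\Omega,f),\Omega')=\operatorname{colim}_r\mathrm{Hom}(\Omega*\Theta[r],\Omega'),$$
because a morphism on the left is $f\times\mathbf R$ at late times.

Hence a functor $\Psi$ on $\mathrm{Path}_B$ that inverts collars has a right Kan extension, with value $\Psi(\Omega*\Theta[r])$ at $(\Omega,f)$. This extension inverts collars. It sends an up-step to the image of an inclusion of ramps, so it inverts up-steps too. Conversely, the same formula shows that a functor inverting collars and up-steps is the right Kan extension of its restriction. ∎

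**Lemma 4.3.3.** The functor $H$ is admissible. Its right adjoints are given by $f^*\Omega=\Omega*\bar\Theta$, with the down-step as counit.

*Proof.* For $\Omega\in\mathrm{Path}_B$ and $\Omega'\in\mathrm{Path}_{B'}$, let $\Pi(\Omega,\Omega')$ be the space of morphisms over $f$. As above,
$$\Pi(\Omega,\Omega')=\operatorname{colim}_r\mathrm{Hom}(\Omega*\Theta[r],\Omega')=\operatorname{colim}_r\mathrm{Hom}(\Omega,\Omega'*\bar\Theta[r]).$$
The transition maps are collars, and appending a ramp or its reverse preserves collars.

Take the left Kan extension of $\Pi$ to $H(B)^{\rm op}\times H(B')$. Extending first in $\Omega'$ gives $\mathrm{Map}(f_!\Omega,\Omega')$. Extending first in $\Omega$ gives $\mathrm{Map}(\Omega,\Omega'*\bar\Theta)$. This is the adjunction.

If $f$ is a collar $(B_\lambda)$, use the ramp $B_{\chi(s)}$. The unit $\Omega\subset\Omega*\Theta*\bar\Theta$ and the counit $\Omega'*\bar\Theta*\Theta\subset\Omega'$ are collars, as we see by scaling the parameter $\lambda$. So $f_!$ is an equivalence.

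Finally, take a disjoint square given by $g,p,q$, and a path $\Omega$ ending at $\{g-p<0\}$. For late times $a,b$, let $\Omega(a,b)$ be $\Omega$ followed by
$$\{g-(1-\chi(s-a))p-\chi(s-b)q<0\}.$$
This is a smooth path for all $a,b$, since the supports are disjoint.

The path $\Omega(a,a+2)$ steps down and then up, while $\Omega(a+2,a)$ steps up and then down. The inclusion of the first in the second commutes with these steps, so it represents the mate. It is a collar, via the family $\Omega(a+\lambda,a+2-\lambda)$. ∎

**Lemma 4.3.4.** Every path is isotopic to a concatenation of ramps and reversed ramps.

*Proof.* Let $h$ define the path. The compact set $\{h=0,\ d_xh=0\}$ splits into $C_+$, where $\partial_sh<0$, and $C_-$, where $\partial_sh>0$. Choose a compactly supported function $b\ge\max(0,\partial_sh)$, with support missing the walls, that vanishes near $C_+$ and equals $\partial_sh$ near $C_-$. For $u$ close to $s$, put
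$$\tilde h(s,u)=h(s)+\int_s^ub.$$
This is nonincreasing in $s$ and nondecreasing in $u$. It equals $h(s)$ near $C_+$ and $h(u)$ near $C_-$. At its other zeros, $d_x\tilde h\ne0$.

Choose a smoothly parametrized staircase $(s(\tau),u(\tau))$ close to the diagonal and stationary near its corners. By Sard's theorem, we may arrange that the coordinates of the corners are not times of points of $C_\pm$.

Deform the diagonal linearly to the staircase. Until the end of this deformation, both coordinates have positive derivative. At the end, a coordinate has zero derivative only at a regular time. So $\tilde h(s(\tau),u(\tau))$ defines a smooth path throughout. The final path is monotone along each segment of the staircase. ∎

### 4.4 Approximation by zigzags

Let $F:P\to\mathrm{Cat}$ be admissible, with fibration $E\to P$. Call a functor $\Phi:\mathrm{Path}\to E$ over $P$ *good* if it sends collars to equivalences, up-steps to cocartesian arrows, and down-steps to cartesian arrows. By §2.2 and Lemma 4.3.3, good functors form the category $\mathrm{Adm}(H,F)$.

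**Proposition 4.4.1.** Evaluation at the constant path is an equivalence $\mathrm{Adm}(H,F)\to F(A)$.

We first reduce to a case with colimits. The functor $\mathrm{Ind}\circ F$ is again admissible. By Lemmas 4.3.4 and 3.3.3, every value of a good functor is obtained from its value at the constant path by applying functors $f_!$ and $f^*$. So it suffices to treat $\mathrm{Ind}\circ F$.

From now on, the fibers of $E$ have filtered colimits, preserved by $f_!$ and $f^*$. Such colimits are also colimits in $E$.

A *step path* starts at $A$ and is constant except for finitely many jumps. Each jump goes up or down along a morphism of $P$. To keep the two kinds apart, we allow up-jumps only at rational times and down-jumps only at irrational times.

We regard a step path as an open set, taking the smaller value at each jump. Morphisms are germs of inclusions, as in Definition 4.3.1. This defines a category $\mathrm{Step}$, and a category $\mathrm{All}$ containing $\mathrm{Step}$ and $\mathrm{Path}$ as full subcategories.

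Slicing by time identifies a step path with a zigzag in $P$. It identifies a morphism with a ladder of commutative squares, one for each jump time, where identity jumps are allowed. We call these *up-squares* and *down-squares*.

For a step path $\gamma$, let $\gamma^j$ be the truncation that keeps the first $j$ jumps. The truncations form a zigzag in $\mathrm{Step}$ lifting the zigzag $\gamma$. A functor $\mathrm{Step}\to E$ over $P$ is *good* if it sends the arrows $\gamma^{j-1}\to\gamma^j$ for up-jumps to cocartesian arrows, and the arrows $\gamma^j\to\gamma^{j-1}$ for down-jumps to cartesian arrows.

Call a square *harmless* if it is disjoint or has two opposite sides that are collars. Under $F$, such a square is adjointable in both directions.

**Lemma 4.4.2.** Evaluation at the constant path identifies good functors on $\mathrm{Step}$ with $F(A)$. A good functor inverts a ladder that is trivial at infinity if all its down-squares are harmless, or if all its up-squares are harmless.

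*Proof.* The category $\mathrm{Step}$ is the filtered union of the full subcategories $\mathrm{Step}_\sigma$ with jumps in a finite set $\sigma$. The category $\mathrm{Step}_\emptyset$ is a point. Adding a last jump time replaces $\mathrm{Step}_\sigma$ by the free cocartesian or free cartesian fibration on it. By §2.2 and induction, good functors on each $\mathrm{Step}_\sigma$ form $F(A)$. Passing to the limit proves the first claim.

Let $\gamma\to\gamma'$ be a ladder with harmless down-squares. We show by induction that $\Phi(\gamma^j)\to\Phi(\gamma'^j)$ is cocartesian. At an up-square, this follows from composition and cancellation of cocartesian arrows. At a down-square, it is the invertibility of the mate. The last arrow lies over an identity, so it is invertible. The other case is dual. ∎

We now consider compact sets $K=K_0\times[a,a']\subset Q\times(t,\infty)$, with $K_0$ as in Construction 3.3.2. An object of $\mathrm{All}$ is *$K$-bounded* if it is invariant in time outside a compact subset of the interior of $K$. An *exhaustion* of $\Omega$ is an increasing sequence in $\mathrm{All}$, lying in one manifold, that has union $\Omega$ and agrees with $\Omega$ outside a fixed $K$.

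**Construction 4.4.3.** We need three kinds of exhaustion. The first two can be chosen inside $K$ when the given object is $K$-bounded.

(a) *A step path is exhausted by smooth paths.* Replace an up-jump at $s$ by a ramp compressed into $[s,s+1/\nu]$. Replace a down-jump by a reversed ramp compressed into $[s-1/\nu,s]$.

(b) *A smooth path $\{h<0\}$ is exhausted by step paths.* Choose a compactly supported $b\ge\max(0,\partial_sh)$, with support missing the walls. Choose a time window and a cutoff function $\beta$ on $Q$, vanishing near the walls, such that $b$ and $\partial_sh$ are supported within the window and where $\beta=1$. For a partition $s_0<\dots<s_r$ of the window, put $b_i=\int_{s_i}^{s_{i+1}}b$ and consider
$$h(s_0)\le h(s_0)+b_0\ge h(s_1)\le h(s_1)+b_1\ge\dots\ge h(s_r).$$
Add $\varepsilon\beta$ to each term. For generic $\varepsilon$, all the terms define cuts. Where $\beta>0$ this is Sard's theorem, and where $\beta=0$ the function $h$ is independent of time.

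Use these cuts as successive values during the window, with the two jumps of each pair placed in $(s_i,s_{i+1})$. Outside the window keep the original path. The resulting step path begins with a down-jump by $\varepsilon\beta$ and ends with the corresponding up-jump.

Take $\varepsilon_{\nu+1}\le\varepsilon_\nu/4$, and partitions so fine that the displayed functions approximate $h$ within $\varepsilon_\nu/4$. These step paths then form an exhaustion. The construction works equally with $b\le\min(0,\partial_sh)$ and the inequalities reversed.

(c) *A $K$-bounded step path has a tight approximation by step paths.* Choose defining functions for its values that are ordered along each jump. Add $\varepsilon_\nu\beta_\nu$ to them, as in Construction 3.3.2, during windows shrinking to $[a,a']$. Also delay up-jumps and advance down-jumps by amounts decreasing to zero.

The terms are $K$-strict, and every $K$-strict morphism into the step path eventually factors through them. They therefore represent the presheaf of $K$-strict morphisms.

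**Lemma 4.4.4.** Let $\mathcal A$ be $\mathrm{Path}$ or $\mathrm{Step}$. Restriction is an equivalence between:

- functors $\mathrm{All}\to E$ over $P$ that send exhaustions to colimits;
- functors $\mathcal A\to E$ over $P$ that send tight approximations of $K$-bounded objects to colimits.

*Proof.* For $K$-bounded $\Omega\in\mathrm{All}$, let $j_K\Omega$ be the presheaf on $\mathcal A$ of $K$-strict morphisms into $\Omega$. If $(\Omega_\nu)$ is an exhaustion inside $K$, compactness gives
$$j_K\Omega=\operatorname{colim}_\nu j_K\Omega_\nu.$$
If $\Omega\in\mathcal A$, then $j_K\Omega$ is its tight approximation. By Construction 4.4.3, every $j_K\Omega$ is therefore an iterated sequential colimit of representables lying in one fiber over $P$.

Let $\Phi$ be a functor of the second kind, and let $\Phi_K(\Omega)$ be its colimit over $j_K\Omega$. The functor $\Phi_K$ agrees with $\Phi$ on $K$-bounded objects of $\mathcal A$, and it preserves exhaustions inside $K$. Hence
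$$\Phi_K(\Omega)=\operatorname{colim}_\nu\Phi(\Omega_\nu)$$
for any such exhaustion by objects of $\mathcal A$.

In particular, for $K\subset K'$ the natural map $\Phi_{K'}\to\Phi_K$ is an equivalence on $K$-bounded objects. The $\Phi_K$ thus glue to an extension $\hat\Phi$ of the first kind, functorially in $\Phi$. If $\Psi$ is of the first kind, the same formula shows that $(\Psi|_{\mathcal A})_K\to\Psi$ is an equivalence. ∎

**Proof of Proposition 4.4.1.** We show that good functors on $\mathrm{Path}$ and on $\mathrm{Step}$ extend to the same class of functors on $\mathrm{All}$. The proposition then follows from Lemma 4.4.2. We use that cocartesian arrows over a fixed $f$ are closed under sequential colimits, as are cartesian arrows.

*Step 1 (from smooth paths to step paths).* A good functor on $\mathrm{Path}$ inverts the maps of tight approximations, since these are collars. So it extends to $\mathrm{All}$. By Construction 4.4.3(a), each arrow between consecutive truncations of a step path is exhausted by up-steps or by down-steps. The extension is therefore good on $\mathrm{Step}$.

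*Step 2 (extending from step paths).* Let $\Phi$ be good on $\mathrm{Step}$. Each map from a term of Construction 4.4.3(c) to the original step path is a composite of three ladders.

- The first removes $\varepsilon_\nu\beta_\nu$, and all its rungs are collars.
- The second moves the up-jumps back, and its down-squares have identity rungs.
- The third moves the down-jumps back, and its up-squares have identity rungs.

Lemma 4.4.2 shows that $\Phi$ inverts all three. So $\Phi$ has an extension $\hat\Phi$.

A ramp is exhausted by increasing staircases: sample it at regular times, and jump to each sampled value slightly afterwards. Thus an up-step is exhausted by composites of arrows $\gamma^{j-1}\to\gamma^j$, and $\hat\Phi$ sends it to a cocartesian arrow. Reversing the ramp shows that down-steps go to cartesian arrows.

*Step 3 (collars).* It remains to show that $\hat\Phi$ inverts a collar $(\Omega_\lambda)$. By compactness, it suffices to work near one value $\lambda_0$. Writing boundaries as graphs in a tubular neighborhood gives defining functions $h_\lambda$ that decrease with $\lambda$. Their differences are $C^1$-small and compactly supported.

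The boundary of $\Omega_{\lambda_0}$ is covered by the three open sets
$$\{\partial_sh_{\lambda_0}<0\},\qquad\{\partial_sh_{\lambda_0}>0\},\qquad\{d_xh_{\lambda_0}\ne0\}.$$
Split the difference using a subordinate partition of unity. This reduces us to an inclusion given by $h\ge h'$ such that one of the following holds on the support $L$ of $h-h'$:

1. $\partial_sh<0$ and $\partial_sh'<0$;
2. $\partial_sh>0$ and $\partial_sh'>0$;
3. every convex combination of $d_xh$ and $d_xh'$ is nonzero.

Apply Construction 4.4.3(b) to $h$ and $h'$ with the same $b$, $\beta$, $\varepsilon_\nu$ and jump times. This gives ladders $Z_\nu\to Z'_\nu$ exhausting the inclusion. The first and last squares have identity rungs.

In case (1), choose $b\ge\max(0,\partial_sh,\partial_sh')$ vanishing near $L$. For a fine partition, $b_i$ and $h(s_i)-h'(s_i)$ have disjoint supports. So the remaining down-squares are disjoint squares.

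In case (2), choose $b\le\min(0,\partial_sh,\partial_sh')$ vanishing near $L$. The remaining up-squares are then disjoint.

In case (3), for large $\nu$, linear interpolation shows that every rung is a collar.

In each case, Lemma 4.4.2 shows that $\Phi(Z_\nu)\to\Phi(Z'_\nu)$ is invertible. Its colimit is the value of $\hat\Phi$ on the given inclusion, which is therefore invertible. ∎

### 4.5 Adjoining adjoints

**Proof of Proposition 4.1.1.** To compare $T_n$ and $T_{n+1}$ naturally in $(\ell,m)$, we place them in one object. For $P=T_n(\ell,m)$, define a 2-category $\mathbb A$ with objects $(t,A)$, where $t\in\mathbf R\cup\{\infty\}$ and $A\in P$.

- At finite times it is $T_{n+1}(\ell,m,\bullet)$.
- At time $\infty$ it is $P$.
- The hom category from $(t,A)$ to $(\infty,B)$ is $\mathrm{Path}_{/B}$, for paths starting at $(t,A)$.

Composition is by concatenation of paths and composition in $P$. The construction is natural in $(\ell,m)$.

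Let $\mathbb A'$ be obtained by inverting collars and up-steps in the hom categories. Localization preserves finite products, so $\mathbb A'$ is again a 2-category.

*Step 1 (a functor to $P^{\rm adj}$).* For $x\in\mathbb A'$, put $N_x=\mathbb A'(x,(\infty,-)):P\to\mathrm{Cat}$. For $F\in\mathrm{Adm}$, define a full subcategory $G_x(F)\subset\mathrm{Nat}(N_x,F)$. It consists of the adjointable transformations if $x$ has finite time, and of all transformations otherwise.

Precomposition with a path preserves down-steps, so it is adjointable by Lemma 4.3.3. Hence $x\mapsto G_x$ is a 2-functor $\mathbb A'\to\mathrm{Fun}(\mathrm{Adm},\mathrm{Cat})$.

For $x=(t,A)$, the functor $G_x$ is evaluation at $A$. This is Proposition 4.4.1 for finite $t$, and the Yoneda lemma for $t=\infty$. By Lemma 2.2.1 and the Yoneda lemma, the evaluation functors span a copy of $P^{\rm adj}$. We obtain
$$r:\mathbb A'\to P^{\rm adj},$$
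which extends $P\to P^{\rm adj}$ and inverts constant paths.

*Step 2 (this functor is a localization).* For $x$ of finite time, $G_x$ is corepresented by $N_x\in\mathrm{Adm}$. Hence
$$\mathrm{Hom}(G_x,G_{(\infty,B)})\simeq N_x(B),$$
so $r$ is an equivalence on hom categories from finite times to $\infty$. By Lemma 4.3.2, it is an equivalence on hom categories from any time to any later time.

Apply Lemma 2.3.1 levelwise in the direction of 2-morphisms. It shows that $P^{\rm adj}$ is the localization at constant paths of both $\mathbb A'$ and its finite-time part.

*Step 3 (assembly).* We now argue levelwise in $(\ell,m)$. Consider maps $\mathbb A\to D$ that invert collars, up-steps and constant paths. By Step 2, restriction identifies them with each of the following:

- maps $T_{n+1}\to D$ that invert collars and constant cells in direction $n+1$;
- maps $T_n\to D$ that are admissible at every level.

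The images of $(t,A)$ and $(\infty,A)$ are equivalent. So the conditions on constant cells in directions $i\le n$ correspond. This gives the monomorphism, and Lemma 4.2.1 identifies its image.

For $n\ge1$, the same equivalence shows compatibility with the point. For $n=0$, use the up-step for the one-element set, whose ramp is the point of $T_1$. ∎

### 4.6 Straightening the cuts

We use repeatedly that (G1) and (G2) are open conditions. In particular, the times in a compact family can be made strictly increasing by a small perturbation. They can then be moved to prescribed values by diffeomorphisms of $\mathbf R$.

**Lemma 4.6.1.** There is an equivalence $|\mathfrak G^k|\simeq|\mathfrak G^{k-1}|$ of presheaves on $\Gamma\times\Delta^{n+1}$, compatible with the point.

*Proof.* Define $\mathfrak G'$ like $\mathfrak G^k$, but replace $h_k$ by a function $g(x,s)$ that is nonincreasing in $s$. The chain in direction $k$ is $\{g(\cdot,t_j)<0\}$, where $t_0\le\dots\le t_p$ are the times in that direction. On faces in earlier directions, require (G2) for $d_xg(x,s)$ at every $s\in[t_0,t_p]$ with $g(x,s)=0$.

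Let $\mathfrak G''\subset\mathfrak G'$ be the part where $g$ is independent of $s$ near the earlier faces. There are maps
$$\mathfrak G^k\to\mathfrak G'\leftarrow\mathfrak G''\to\mathfrak G^{k-1},$$
where the first sets $g=h_k-s$ and the last forgets $g$ and the times. We check each levelwise, using (S2).

*The first map.* Subtracting $\varepsilon(s-t_0)$ deforms a compact family into the subsheaf where $\partial_sg<0$. There, the equation $g(x,h_k(x))=0$ defines $h_k$. Linear interpolation from $g$ to $h_k-s$ preserves the zero set and the conormal rays.

*The second map.* Take a bump function $\beta$ of small support, equal to $1$ near $0$, and put
$$\psi=1-\prod_{i<k}\prod_j\big(1-\beta(h_i-t^i_j)\big).$$
Deform $g$ through $g(x,\,s+\lambda\psi(x)(t_0-s))$, for $0\le\lambda\le1$. The core can only shrink. The deformation ends in $\mathfrak G''$ and preserves it.

At a point in the support of $\psi$, let $i$ be the first direction contributing to $\psi$. The point is close to an $i$-face, so (G1) and (G2) for that face hold there. The conormal in direction $k$ changes by a multiple of $d\psi$, which lies in the span of $dh_i,\dots,dh_{k-1}$. Independence is therefore preserved.

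*The third map.* Normalize the times to $t_j=j$. The choices of $g$ for a given chain of cuts then form a convex set. It is nonempty: choose decreasing defining functions that agree near the earlier faces, and interpolate between them. ∎

Let $\mathfrak S^k\subset\mathfrak G^n$ consist of the families that are *standard* in directions $i\le k$. This means that the times in these directions are locally constant, and that the germ along each $i$-face is $A\times\mathbf R^{n-i+1}$ with $h=\iota$. Here $A$ is a locally constant object of $T_{i-1}$. Thus $\mathfrak S^0=\mathfrak G^n$.

**Lemma 4.6.2.** The restriction $\mathrm{Map}(|\mathfrak S^{k-1}|,D)\to\mathrm{Map}(|\mathfrak S^k|,D)$ is a monomorphism onto the maps that invert constant cells in direction $k$.

*Proof.* Fix all indices except the $k$th. We apply Corollary 2.3.2 to $X=|\mathfrak S^{k-1}|$ and $X'=|\mathfrak S^k|$, with $W$ the edges of the form $A\times\mathbf R^{n-k+1}$.

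Shrinking their length deforms these edges to degenerate edges of $X$. Shrinking the later times deforms them to degeneracies of constant cells. So inverting $W$ at all levels is the condition in the statement. Hypothesis (1) is immediate.

For the other hypotheses, fix the germs along the earlier faces. We may also fix strictly increasing times in directions $i\ge k$. To do so, apply the normalizing diffeomorphisms to both $h_i$ and $\iota_i$, which preserves standard germs.

*Hypothesis (2).* By (S2), it suffices to lift a smooth homotopy of the germs along the $k$-faces, starting from a family of grids over a disk.

By (G2), the parameter vector field of the homotopy has a lift that preserves $h_k,\dots,h_n$ and the last cut, and is trivial near the earlier faces. The faces are compact, so its flow trivializes the homotopy of these data. We can therefore keep $M$, the last cuts and $h_k,\dots,h_n$ fixed.

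Extend the homotopy of $h_1,\dots,h_{k-1}$ by a cutoff function. Away from the earlier faces, the only condition on these functions is the convex condition of lying between the appropriate times.

It remains to extend the homotopy of $\iota$, relative to the earlier faces. Choose compact neighborhoods of the cores, forming a trivial family over the disk. They have no closed components, since they immerse in $\mathbf R^n$. The faces have codimension two. So each neighborhood is built from a neighborhood of the faces by handles of index less than $n$, and Theorem 3.1.1 gives the extension.

*Hypothesis (3).* Shrinking the later times reduces us to the case where all later indices are zero. For $k=1$ the core is empty.

For $k\ge2$, the core is a compact $(k-2)$-manifold $N$ with corners, divided into pieces by the earlier faces. By (G2), it has a neighborhood
$$N\times\mathbf R\times\mathbf R^{n-k+1}$$
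whose last coordinates are $h_k,\dots,h_n$ and whose cut is $N\times(-\infty,0)\times\mathbf R^{n-k+1}$. We choose this product structure to be standard near the earlier faces.

The derivative of $\iota$ in the last coordinates gives a map $N\to\mathrm O(n)/\mathrm O(k-1)$, constant near the earlier faces. The target is $(k-2)$-connected, so this map is nullhomotopic relative to those faces.

By Theorem 3.1.1, $\iota$ is therefore regularly homotopic, relative to those faces, to $\iota_0\times\mathrm{id}$. Here $\iota_0:N\times\mathbf R\to\mathbf R^{k-1}$ is an immersion near $N$ that takes the interior of each piece into its open box. Finally, deform $h_1,\dots,h_{k-1}$ linearly to $\iota_0$. The result is standard. ∎

**Lemma 4.6.3.** The subsheaf of $\mathfrak S^n$ on which $h=\iota$ is equivalent to $\mathfrak S^n$ after applying $|{-}|$.

*Proof.* All faces are standard, so we may treat each box $Q=\prod_i[a_i,b_i]$ between consecutive walls separately. Degenerate boxes are already standard. For the others, extend the boundary germ by invariance over the $\delta$-neighborhood of $\partial Q$, for a small $\delta$.

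Choose a bounded vector field $v=\sum_iv_i(x_i)\partial_i$, with $v_i>0$ on $(-\infty,a_i+\delta)$, with $v_i<0$ on $(b_i-\delta,\infty)$, and with $v_i=0$ in between. The extended boundary germ is invariant under $v$.

Let $\varphi_\lambda$ be the flow of $v$. Replace $(\iota,h)$ by $(\varphi_\lambda\iota,\varphi_\lambda h)$, and attach the extended boundary germ over $Q\setminus\varphi_\lambda(Q)$.

For a compact family and large $\lambda$, the map $\iota$ now takes the core, apart from its faces, into the interior of $Q$. We may then deform $h$ linearly to $\iota$. Both deformations preserve the condition $h=\iota$, so (S2) applies. ∎

**Proof of Proposition 4.1.2.** Lemma 4.6.1 gives $|\mathfrak G^0|\simeq|\mathfrak G^n|=|\mathfrak S^0|$. Applying Lemma 4.6.2 for $k=1,\dots,n$ identifies $\mathrm{Map}(|\mathfrak G^0|,D)$ with the space of maps $|\mathfrak S^n|\to D$ that invert all constant cells.

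The subsheaf in Lemma 4.6.3 is the sheaf of chains of morphisms in the categories $P(V)$ of Lemma 3.3.3. By these two lemmas, maps $|\mathfrak S^n|\to D$ are the same as maps $T_n\to D$ that invert collars. Imposing the condition on constant cells gives $\mathrm{Th}_n(D)$. Every comparison preserves the point. ∎
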